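\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\qedsymbol}{\#}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rico}{\mathring{\mathrm{Ric}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lo}{\mathcal{L}}

\title{\textbf{Ricci Flow with Surgery on Four-manifolds with Almost Positive Isotropic Curvature}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
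We extend the Ricci flow with surgery of Hamilton, Chen--Zhu and Chen--Tang--Zhu to a pointwise curvature condition which is satisfied by every metric of positive isotropic curvature on a compact four-manifold, but which allows the isotropic curvature to be negative. No bound on volume, diameter or injectivity radius is assumed. The manifolds satisfying the condition are orbifold connected sums of finite quotients of $\Sp^4$ and of weighted projective planes. The simply connected ones are exactly the smooth manifolds $k\CP\#l\CPb$. A second condition characterizes the connected sums of $\CP$, $\CPb$ and $\Sp^2\times\Sp^2$. We also determine the simply connected manifolds which appear just beyond Margerin's sharp pinching constant.
\end{abstract}

\section{Introduction}

The Ricci flow $\partial_tg=-2\Ric$ has led to a complete understanding of compact four-manifolds with \textbf{positive isotropic curvature}, that is, with
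$$R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0$$
for all orthonormal four-frames. Hamilton \cite{Ha97} found the pinching estimates and the surgery procedure. Using the methods of Perelman \cite{P}, Chen and Zhu \cite{CZ} proved that, in the absence of essential incompressible space forms, the flow becomes extinct after finitely many surgeries. The manifold is then a connected sum of copies of $\Sp^4$, $\mathbb{RP}^4$ and the two $\Sp^3$-bundles over $\Sp^1$. Chen, Tang and Zhu \cite{CTZ} removed the topological hypothesis by running the flow on orbifolds. There are also a conformally invariant version \cite{CZ14}, a version for complete orbifolds of bounded geometry \cite{Hu}, and versions in higher dimensions \cite{Br,BT}.

These results stop at the boundary of the cone of positive isotropic curvature. That boundary contains the curvature tensors of $\CP$ and $\Sp^2\times\Sp^2$, and metrics lying on it are rigid \cite{MW}. The gap theorems of Petersen--Tao \cite{PT} and Chang--Gursky--Zhang \cite{CGZ} go slightly past such a borderline. They rest on compactness at a single scale, and their hypotheses exclude long necks. On the other hand, the boundary cannot be crossed everywhere. By Hoelzel's theorem \cite{Ho}, an open convex invariant cone of curvature tensors which contains that of $\Sp^2\times\R^2$ is stable under surgery on circles. Hence a lower bound $-\eps R$ for the isotropic curvature, with $R>0$, allows every finitely presented fundamental group.

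In this paper we cross the boundary near the Einstein tensors. Fix $0<\delta<\frac16$. Our first condition is that $R>0$ and, for all orthonormal four-frames,
\begin{equation}\tag{I}
\begin{aligned}
R_{1313}+R_{1414}+R_{2323}+R_{2424}&>\delta R,\\
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}&>\delta\,|\Rico|^2/R-\eps R .
\end{aligned}
\end{equation}
Every metric of positive isotropic curvature on a compact manifold satisfies (I) for some $\delta$ and all $\eps>0$. So does the Fubini--Study metric. Our second condition uses the eigenvalues of the blocks of the curvature operator, recalled in Section 2:
\begin{equation}\tag{II}
a_1+\eps R>0,\qquad c_1+\eps R>0,\qquad b_3^2<(a_1+\eps R)(c_1+\eps R).
\end{equation}
It relaxes the last inequality in the restricted isotropic curvature pinching of \cite{CZ}, and it holds on $\Sp^4$, $\CP$, $\Sp^2\times\Sp^2$ and $\Sp^3\times\R$.

All four-dimensional orbifolds below are compact and have only isolated singular points. A \textbf{spherical orbifold} is a quotient of $\Sp^4$ by a finite subgroup of $O(5)$. An \textbf{orbifold connected sum} \cite[\S2]{CTZ} is formed from a disjoint union of orbifolds by choosing finitely many pairs of points with conjugate isotropy groups, removing small balls around them, and identifying the boundaries in pairs. Both points of a pair may lie on the same orbifold. A connected orbifold is \textbf{$\omega$-symmetric}, with model $\CP$ or $\Sp^2\times\Sp^2$, if after scaling its curvature tensor is everywhere within $\omega$ of that of the Einstein model with $R=2$, and $|\nabla^k\Rm|\le\omega$ for $1\le k\le\omega^{-1}$.

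Our main result is the following.

\begin{theorem}\label{main}
Given $\delta\in(0,\frac16)$ and $\omega>0$, there is $\eps>0$ with the following property. Let $(M,g)$ be a compact four-manifold satisfying {\rm(I)} or {\rm(II)}. Then there are times $0=t_0<\dots<t_{n+1}\le 2/\min R(g)$ and smooth Ricci flows on orbifolds $M_k\times[t_k,t_{k+1})$, $0\le k\le n$, starting from $(M,g)$, such that, with $M_{n+1}=\emptyset$:

{\rm(i)} $M_{k+1}$ arises from $M_k$ by Hamilton's surgery on finitely many necks $\Sp^3/\Gamma\times\mathbb I$ and by discarding finitely many pieces;

{\rm(ii)} $M_k$ is diffeomorphic to an orbifold connected sum of the components of $M_{k+1}$, spherical orbifolds and $\omega$-symmetric orbifolds;

{\rm(iii)} in case {\rm(I)}, all these $\omega$-symmetric orbifolds have model $\CP$.

\noindent In case {\rm(II)}, $\eps$ depends only on $\omega$.
\end{theorem}

This gives the following classifications. The empty connected sum is $\Sp^4$.

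\begin{corollary}\label{corI}
For each $\delta\in(0,\frac16)$ there is $\eps>0$ such that every compact four-manifold satisfying {\rm(I)} is diffeomorphic to an orbifold connected sum of finite quotients of $\Sp^4$ and of weighted projective planes. Its fundamental group is virtually free. A compact simply connected four-manifold admits a metric satisfying {\rm(I)} if and only if it is diffeomorphic to $k\CP\#l\CPb$ for some $k,l\ge0$.
\end{corollary}

\begin{corollary}\label{corII}
There is $\eps>0$ such that every compact four-manifold satisfying {\rm(II)} has virtually free fundamental group. A compact simply connected four-manifold admits such a metric if and only if it is diffeomorphic to a connected sum of copies of $\CP$, $\CPb$ and $\Sp^2\times\Sp^2$.
\end{corollary}

Margerin \cite{Ma} proved that a compact four-manifold with $R>0$ and $|W|^2+2|\Rico|^2<\frac16R^2$ is diffeomorphic to $\Sp^4$ or $\mathbb{RP}^4$. Here $|W|^2=W_{ijkl}W^{ijkl}$, and equality holds on $\CP$ and on $\Sp^3\times\R$.

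\begin{corollary}\label{corM}
There is $\eps>0$ such that a compact simply connected four-manifold admits a metric with $R>0$ and $|W|^2+2|\Rico|^2<(\frac16+\eps)R^2$ if and only if it is diffeomorphic to $k\CP\#l\CPb$ for some $k,l\geq 0$.
\end{corollary}

The constants $\eps$ are not explicit. The first inequality of (I) cannot be dropped from Corollary \ref{corI}, as $\Sp^2\times\Sp^2$ shows. We do not know whether it can be dropped at the cost of admitting pieces modelled on $\Sp^2\times\Sp^2$; we obtain such pieces only under (II).

The main difficulty is that conditions (I) and (II) are not preserved by the curvature ODE. Near $\CP$, negative isotropic curvature grows faster than $R$. Moreover, the initial metric may involve arbitrarily many scales, so the error has arbitrarily many doubling times in which to grow. We show that it stays of order $\eps$ where $tR\le2$. The barrier used for this is not convex, and the Bianchi identity absorbs the resulting gradient terms. Where $tR\ge 2$, we show that either the isotropic curvature is uniformly positive or the whole component is $\omega$-symmetric and can be discarded.

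The second step needs the estimate $|\nabla\Rm|\le N(R+1/t)^{3/2}$ with $N$ independent of the initial metric. Perelman's constants depend on that metric, so we prove the estimate by the maximum principle, without noncollapsing. The idea of dividing the gradient by a supersolution is due to Huisken and Sinestrari \cite{HS} for mean curvature flow, and the use of the Bianchi identity in gradient estimates goes back to Hamilton \cite{Ha82}. The supersolution $(\tr S\cdot\det S)^{3/10}$, with $S$ close to $\frac13Rg-\Ric$, appears to be new.

Section 2 contains the algebra. Section 3 proves the pinching and derivative estimates, and Section 4 identifies the symmetric components. In Section 5 we combine these with the surgery construction of \cite{Ha97,CZ,CTZ}, which we quote, and prove the results above. The Appendix proves a concavity inequality.

\section{Preliminaries}

Write the curvature operator on $\Lambda^2_+\oplus\Lambda^2_-$ in blocks $A,B,{}^tB,C$, normalized so that
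$$A_{11},\,C_{11}=R_{1212}+R_{3434}\pm2R_{1234},\qquad B_{11}=R_{1212}-R_{3434}.$$
Let $a_1\le a_2\le a_3$ and $c_1\le c_2\le c_3$ be the eigenvalues of $A$ and $C$, and let $b_1\le b_2\le b_3$ be the singular values of $B$. Put
$$s=\tr A=\tr C=R/2,\qquad x=a_1+a_2,\qquad y=c_1+c_2,\qquad b=b_3 .$$
The block $B$ is identified isometrically with $\Rico$. The minimum over all frames of the left side of the first line of (I) is $(x+y)/2$, and that of the second line is $\min(x,y)$. Reversing the orientation interchanges $A$ and $C$, and our estimates are symmetric in them. We always have $s>0$.

A prime denotes the forward derivative along Hamilton's curvature ODE. If $f$ is a convex invariant function of the curvature, then $f'$ is upper semicontinuous, and $\heat f\le f'$ in the barrier sense along the Ricci flow. If $f$ is also homogeneous of degree one, we put $\D f=f'-(f/s)s'$. From \cite{Ha86,Ha97} we have
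\begin{equation}\label{ode}
\begin{gathered}
s'=s^2+|B|^2,\qquad a_1'\ge a_1^2+2a_2a_3+b_1^2,\\
x'\ge 2a_3x+a_1^2+a_2^2+b_1^2+b_2^2,\qquad b'\le(a_3+c_3)b+2b_1b_2,
\end{gathered}
\end{equation}
and likewise for $c_1$ and $y$. The letter $N$ denotes large constants which may change from line to line. They never depend on $\eps$, on the parameter $\alpha$ below, or on the solution.

The following functions interpolate between pinching quantities of Hamilton \cite{Ha97}. For $0<\theta\le1$ and $0<\mu\le1$ put
$$P=\frac{a_1+\theta a_2}{1+\theta},\qquad Q=\frac{c_1+\theta c_2}{1+\theta},\qquad
F_{\theta,\mu}=\max_{p^2+q^2=1}\bigl(2\mu pq\,b-p^2P-q^2Q\bigr).$$
Then $a_1\le P\le x/2\le s/3$. The function $F=F_{\theta,\mu}$ is convex and homogeneous of degree one, and $F\le0$ means that $P,Q\ge0$ and $\mu^2b^2\le PQ$. A maximizer $(p,q)$, which we take with $p,q\geq 0$, is an eigenvector of a symmetric $2\times2$ matrix. Thus $p(P+F)=\mu qb$ and $q(Q+F)=\mu pb$. With $w=\mu pq\,b$ we get
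\begin{equation}\label{eig}
p^2(P+F)=q^2(Q+F)=w,\qquad \mu^2b^2=w\,(P+Q+2F).
\end{equation}

\begin{lemma}\label{F}
If $\mu<1$ and $F\le s$, then $|\Rm|\le Ns$ and $F'\le Ns|F|-N^{-1}b^2$. The constant is locally uniform in $(\theta,\mu)$.
\end{lemma}

\begin{proof}
The first assertion follows from $x,y\ge-2F$ and $\mu b\le F+(P+Q)/2$. Since $(1+\theta)P=(1-\theta)a_1+\theta x$, (\ref{ode}) gives
\begin{equation}\label{P}
P'\ge2a_3P+\frac{a_1^2+\theta a_2^2}{1+\theta}+\frac{b_1^2+\theta b_2^2}{1+\theta},
\end{equation}
and the middle term is at least $P^2$. By (\ref{eig}), $p^2P^2+q^2Q^2=\mu^2b^2-4wF+F^2$. Using $2pq\le1$, we obtain for each maximizer the upper bound
$$2F(p^2a_3+q^2c_3+2w)-\Bigl[(\mu b-b_1)^2+2\mu b_1(b-b_2)+\frac{\theta(b_2^2-b_1^2)}{1+\theta}\Bigr]$$
for the derivative. If the bracket vanished with $b>0$, then $\mu b=b_1=b_2=b$, which is impossible. So the bracket is at least $N^{-1}b^2$.
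\end{proof}

Let $m$ be twice the largest eigenvalue of $\Rico$. This function is convex, and $m\le s/3$ is equivalent to $\Ric\le\frac13Rg$.

\begin{lemma}\label{m}
For every $\gamma>0$ there is $\gamma_1>0$ such that $\D m<0$ whenever
$$s=1,\qquad a_1,c_1\ge0,\qquad a_1+c_1\ge2b-\gamma_1,\qquad m\ge\tfrac13+\gamma .$$
\end{lemma}

\begin{proof}
By compactness and semicontinuity it suffices to treat $\gamma_1=0$. Then $b\le\frac13$. Take any frame diagonalizing $\Rico$, with eigenvalues $r_1\ge\dots\ge r_4$. In the associated bases $B$ is diagonal with entries $\beta_i=r_1+r_{i+1}$. We have $b=\beta_1\ge\beta_2\ge|\beta_3|$ and $\sum\beta_i=m\le1$. The numbers $\lambda_i=A_{ii}+C_{ii}$ satisfy $\lambda_i\ge2b$ and $\sum\lambda_i=2$.

The sectional curvature of $e_1\wedge e_{i+1}$ is $\lambda_i/4+\beta_i/2$. So the equation $\Ric_{11}'=2\sum_jR_{1j1j}\Ric_{jj}$ shows that $2\Rico(e_1,e_1)$ has derivative $\sum\lambda_i\beta_i+|B|^2-m^2$. Now
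$$\textstyle\sum\lambda_i\beta_i\le2bm+(2-6b)b,\qquad |B|^2\le2b^2+(m-2b)^2 .$$
Therefore
$$\D m\le E:=2b(1-m)-m\bigl(1+2b^2+(m-2b)^2\bigr).$$
If $m\ge\frac12$, then $E\le\frac13-\frac12<0$. If $\frac13<m\le\frac12$, then $\partial E/\partial b\ge2(1-m)(1-2m)\ge0$ for $b\le\frac13$. Hence $E\le E|_{b=1/3}=(\frac13-m)(2-m+m^2)<0$.
\end{proof}

The next lemma is proved in the Appendix. For a positive definite symmetric $4\times4$ matrix $S$, put $\Psi_0(S)=(\tr S\cdot\det S)^{3/10}$.

\begin{lemma}\label{conc}
There is a universal $N$ such that, if $|\kappa-\frac12|\le N^{-1}$ and $T_1,\dots,T_4$ are symmetric matrices with $\sum_k(T_k)_{kj}=-\kappa\tr T_j$ for all $j$, then
$$\sum_kd^2\Psi_0(T_k,T_k)\le-N^{-1}\Psi_0\,(\tr S)^{-2}\sum_k|T_k|^2 .$$
\end{lemma}

\noindent\textbf{Choice of constants.} Fix $\gamma>0$ so small that Lemma \ref{conc} applies to $\kappa=(\frac12-\lambda)/(4\lambda-1)$, where $\lambda=\frac13+\gamma$. Take $\gamma_1$ from Lemma \ref{m}. Fix $\theta_*,\mu_*\in(0,1)$ with $2\theta_*+2(1-\mu_*)/(3\mu_*)\le\gamma_1$. From now on $F=F_{\theta,\mu}$, where
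$$(\theta,\mu)=(1,\delta/8)\ \text{ in case (I)},\qquad(\theta,\mu)=(\theta_*,\mu_*)\ \text{ in case (II)}.$$

\noindent\textbf{The standard cap.} Hamilton's surgery glues in the quotient by $\Gamma$ of a fixed rotationally symmetric cap $dr^2+\varrho(r)^2g_{\Sp^3}$. Its profile is prescribed near the cylindrical end, and any positively curved continuation may be used. Let $K_0$ and $K_1$ be its radial and tangential sectional curvatures. If we regard $K_1$ as a function of $\varrho$, then $K_0=K_1+\frac12\varrho\,dK_1/d\varrho$. Near the cylindrical end $0<K_0<K_1$. We continue the profile with $d\log K_1/d\log\varrho\in(-2,0]$, and with $K_1$ constant near the tip. Then $0\le K_0\le K_1$ everywhere, so that
\begin{equation}\label{cap}
A=C=\tfrac s3\,\mathrm{Id},\qquad b=m=K_1-K_0\le s/3\qquad\text{on the cap.}
\end{equation}
A Ricci flow with surgery has \textbf{accuracy $\alpha$} if, at every point altered by a surgery, $(\Rm/s,\nabla\Rm/s^{3/2},\nabla^2\Rm/s^2)$ is within $\alpha$ of its value at some point of the cap. We allow components to be discarded at any time.

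Each inequality proved below by the maximum principle holds strictly on the altered regions. A first point of equality is therefore unaltered, and we may argue there as for a smooth solution, in an orbifold chart if necessary.

\section{Pinched Solutions}

\subsection{Persistence of the pinching}

Let $\Lo=\partial_t-\Delta-2\nabla\log s\cdot\nabla$ and $u_\eta=F/s+\eta|B|^2/s^2$. Where $F\le s$ we have
$$\heat\frac{|B|^2}{s}\le N|B|^2-2s\Bigl|\nabla\frac Bs\Bigr|^2 .$$
Together with Lemma \ref{F}, this gives a constant $N_1$ such that, for all small $\eta$,
\begin{equation}\label{Lu}
\Lo u_\eta\le N_1s|u_\eta|-\frac{|B|^2}{N_1s}-2\eta\Bigl|\nabla\frac Bs\Bigr|^2 .
\end{equation}

\begin{lemma}\label{init}
For small $\eps$, conditions {\rm(I)} and {\rm(II)} each imply $F<2\eps s-N^{-1}|B|^2/s$.
\end{lemma}

\begin{proof}
In case (I) we may assume $Q\ge P$. Then $Q>\delta s$ and $P>\delta|B|^2/(4s)-\eps s$. Since $2\mu pq\,b\le\frac12q^2Q+2\mu^2b^2/(\delta s)$, we have
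$$F\le\frac{\delta|B|^2}{32s}-\min(P,Q/2)<\eps s-\frac{\delta|B|^2}{16s}.$$
In case (II) we have $F_{\theta,1}<2\eps s$. Also $F_{\theta,\mu}=-\frac12(P+Q)+\bigl(\frac14(P-Q)^2+\mu^2b^2\bigr)^{1/2}$, and for $\mu=1$ the square root is at most $s/2$. Hence $F_{\theta,1}-F_{\theta,\mu}\ge(1-\mu^2)b^2/s$.
\end{proof}

Fix $\eta<\min\{(1-\mu)/8,\,1/(2N_1^2)\}$ so small that (\ref{Lu}) holds for $\eta$ and $2\eta$, and that Lemma \ref{init} gives $u_{2\eta}<2\eps$. Write
$$u=u_\eta,\qquad \bar u=u_{2\eta}=u+\eta|B|^2/s^2 .$$
By (\ref{cap}), if the accuracy is small then
\begin{equation}\label{ucap}
u\le\bar u\le-(1-\mu)/5\qquad\text{on regions altered by surgery.}
\end{equation}
A flow with surgery of accuracy $\alpha$ is called \textbf{$\alpha$-pinched} if $\bar u\le2\alpha$ everywhere and, in case (I), also $x+y\ge\delta's$. The constant $\delta'\in(0,\delta)$ is fixed in the next proof. Such a flow has $|\Rm|\le Ns$.

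\begin{proposition}\label{persist}
Let $\alpha$ be small, $N_2=N_1+1$ and $\eps\le\frac12\alpha e^{-N_2}$. Consider a flow with surgery of accuracy $\alpha$ whose initial metric satisfies {\rm(I)} or {\rm(II)}. Suppose that, for $t<T$,
\begin{equation}\label{rule}
u<-\alpha\qquad\text{wherever } ts\ge1 .
\end{equation}
Then the flow is $\alpha$-pinched on $[0,T]$.
\end{proposition}

\begin{proof}
Put $\phi=\alpha e^{N_2(ts-1)}$. We claim that for $t<T$
$$\bar u<2\alpha,\qquad u<\phi\ \text{ where } ts\le1,\qquad x+y>\delta's\ \text{ in case (I)}.$$
These inequalities hold initially and on altered regions. Consider a first point at which one of them fails. Up to that time $u\le\alpha$ everywhere.

Suppose $\bar u=2\alpha$. Then $\eta|B|^2/s^2=\bar u-u\ge\alpha$. So (\ref{Lu}) gives $\Lo\bar u\le\alpha s\bigl(2N_1-(N_1\eta)^{-1}\bigr)<0$, a contradiction.

Suppose $u=\phi$. Then $ts<1$ by (\ref{rule}). Also $\eta|B|^2/s^2\le2\alpha$, so $|B|\le s/4$. The Bianchi identity $\operatorname{div}\Rico=\frac12\nabla s$ reads
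$$\bigl(\tfrac12g-\Rico/s\bigr)\nabla\log s=\operatorname{div}(\Rico/s),$$
whence $|\nabla\log s|\le8|\nabla(B/s)|$. Since $\Lo(ts)\ge s-2ts|\nabla\log s|^2$, we have
$$\Lo\phi\ge\phi\bigl(N_2s-(2N_2+N_2^2)|\nabla\log s|^2\bigr).$$
Therefore
$$0\le\Lo(u-\phi)\le-\phi s+\bigl((2N_2+N_2^2)\alpha-\eta/32\bigr)|\nabla\log s|^2<0$$
for small $\alpha$, a contradiction.

Suppose $x+y=\delta's$. If $\alpha\le\delta'$, then $F\le2\alpha s$ implies $|x|+|y|+|B|\le N\delta's$, with $N$ independent of $\delta'$. By (\ref{ode}),
$$(x+y-\delta's)'\ge2s(x+y)-2x^2-2y^2-\delta'(s^2+|B|^2)\ge\delta's^2(1-N\delta').$$
We fix $\delta'$ so that this is positive, and again obtain a contradiction.
\end{proof}

\subsection{Improvement of the pinching}

Let $Z$ be the set of all limits of $\Rm/s$, taken at points of $\alpha_i$-pinched flows with $\alpha_i\to0$ and $ts\to\infty$. It is a compact invariant set of curvature tensors with $s=1$. On $Z$ we have $F\le0$, hence $x,y\ge0$. In case (I) we also have $x+y\ge\delta'$.

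\begin{lemma}\label{soft}
Let $f$ be convex, invariant and homogeneous of degree one. Suppose that $f_0=\max_Zf$ exceeds the supremum of $f/s$ on the standard cap. Then $\D f\ge0$ at some point of $Z$ where $f=f_0$.
\end{lemma}

\begin{proof}
Suppose not. By semicontinuity there are $\vartheta>0$ and a neighborhood $U$ of $Z$ in $\{s=1\}$ such that $f<f_0+\vartheta$ on $U$, $\D f\le-\vartheta$ on $U\cap\{f\ge f_0-\vartheta\}$, and $f/s<f_0-2\vartheta$ on the cap. Choose $L\ge1$ so that $\Rm/s\in U$ wherever $ts\ge L$, for all $\alpha$-pinched flows with $\alpha$ small.

Put $\psi=2\vartheta s\,(ts/L)^{-\nu}$ with $0<\nu<1$. We claim that $f<(f_0-\vartheta)s+\psi$ wherever $ts\ge L$. This holds where $ts=L$ and on altered regions. As $\psi$ is concave in $s$, we have $\heat\psi\ge(1-\nu)(\psi/s)s'-\nu\psi/t$. At a first point of equality it follows that
$$0\le\D f+\nu\psi\,(s'/s+1/t)\le-\vartheta s^2(1-N\nu).$$
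This is impossible for small $\nu$, which proves the claim. Letting $ts\to\infty$ gives $f\le f_0-\vartheta$ on $Z$, a contradiction.
\end{proof}

\begin{proposition}\label{ric}
There is $L$ such that, for small $\alpha$, every $\alpha$-pinched flow satisfies $\Ric\le(\frac13+\frac\gamma2)Rg$ wherever $ts\ge L$.
\end{proposition}

\begin{proof}
It suffices to show that $m<\frac13+\gamma$ on $Z$. In each use of Lemma \ref{soft} below, the hypothesis on the cap follows from (\ref{cap}).

\textbf{Step 1.} \emph{On $Z$ we have $a_1,c_1\ge0$.} If $a_1<0$ at a point of $Z$, then $a_2\ge-a_1>0$, so $a_1'>0$ by (\ref{ode}). The same holds for $c_1$. Hence $f=\max(-a_1,-c_1)$ has $\D f<0$ wherever it is positive, and Lemma \ref{soft} applies.

\textbf{Step 2.} \emph{On $Z$ we have $F_{\theta_*,\mu_*}\le0$.} In case (II) this is already known. In case (I), consider the set of parameters in $(0,1]\times(0,1)$ for which the corresponding function is nonpositive on $Z$. It is closed and nonempty, and we show that it is open.

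Let $(\theta_0,\mu_0)$ belong to it, and let $(\theta_1,\mu_1)$ be within distance $h$ of it. Suppose that $f=F_{\theta_1,\mu_1}$ has a positive maximum on $Z$. At a maximum point, let $P,Q,p,q,w$ refer to $(\theta_1,\mu_1)$. By Step 1, replacing $\theta_1$ by $\theta_0$ changes $P$ and $Q$ by factors $1+O(h)$. By (\ref{eig}), $p^2P+q^2Q\le2w$. Testing $F_{\theta_0,\mu_0}\le0$ with the same $(p,q)$ therefore gives
$$0<f\le Nhw .$$
On the other hand, $P+Q\ge\frac12\theta_1(x+y)\ge\frac12\theta_1\delta'$, so $b^2\ge N^{-1}w$ by (\ref{eig}). Lemma \ref{F} now yields $\D f\le(Nh-N^{-1})w$. For small $h$ this is negative, contradicting Lemma \ref{soft}. So the set is all of $(0,1]\times(0,1)$.

\textbf{Step 3.} Taking $p=q$ in Step 2 gives $2\mu_*b\le P+Q\le\min\{\frac23,\,a_1+c_1+2\theta_*\}$, where $P$ and $Q$ now refer to $\theta_*$. Hence $a_1+c_1\ge2b-\gamma_1$ on $Z$. Lemmas \ref{m} and \ref{soft} then show that $\max_Zm<\frac13+\gamma$.
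\end{proof}

\subsection{Derivative estimates}

\begin{proposition}\label{grad}
For small $\alpha$, every $\alpha$-pinched flow satisfies
$$|\nabla\Rm|\le N(s+1/t)^{3/2},\qquad|\nabla^2\Rm|+|\partial_t\Rm|\le N(s+1/t)^2 .$$
\end{proposition}

\begin{proof}
Let $\lambda=\frac13+\gamma$, and put
$$S=\lambda Rg-\Ric+(N_3/t)\,g,\qquad\sigma=\tr S .$$
By Proposition \ref{ric} and $|\Rm|\le Ns$, we can fix $N_3$ so that all eigenvalues of $S$ are comparable to $s+1/t$. In Uhlenbeck's gauge, $|\heat S|\le N\sigma^2$. The Bianchi identity gives $\operatorname{div}S=-\kappa\nabla\sigma$ with $\kappa=(\frac12-\lambda)/(4\lambda-1)$. So Lemma \ref{conc} applies to $T_k=\nabla_kS$, and
$$\heat\Psi_0(S)\ge N^{-1}\sigma^{-1/2}|\nabla S|^2-N\sigma^{5/2}.$$
Also
$$\heat\bigl(\sigma^{-1/2}|\Rm|^2\bigr)\le-\sigma^{-1/2}|\nabla\Rm|^2+N\sigma^{-1/2}|\nabla\sigma|^2+N\sigma^{5/2}.$$
For a small constant $\nu>0$, the function $\Psi=\Psi_0(S)-\nu\sigma^{-1/2}|\Rm|^2$ is therefore comparable to $\sigma^{3/2}$ and satisfies
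$$\heat\Psi\ge N^{-1}\sigma^{-1/2}|\nabla\Rm|^2-N\sigma^{5/2}.$$

By Kato's inequality, $\heat|\nabla\Rm|\le N\sigma|\nabla\Rm|$ where $\nabla\Rm\ne0$. The ratio $|\nabla\Rm|/\Psi$ tends to zero as $t\to0$, and it is uniformly bounded on altered regions. At a first point where it reaches a larger value $J$,
$$0\le\heat\bigl(|\nabla\Rm|-J\Psi\bigr)\le J\sigma^{5/2}(N-N^{-1}J^2).$$
This bounds $J$ and proves the first estimate.

Given that estimate, the evolution equations of $\nabla\Rm$ and $\nabla^2\Rm$ yield
$$\heat\frac{|\nabla\Rm|^2}{\sigma^3}\le-\frac{|\nabla^2\Rm|^2}{\sigma^3}+N\sigma,\qquad
\heat\frac{|\nabla^2\Rm|^2}{\sigma^4}\le N\frac{|\nabla^2\Rm|^2}{\sigma^3}+N\sigma .$$
Add a large multiple of the first inequality to the second and apply the maximum principle. This bounds $|\nabla^2\Rm|/\sigma^2$, and hence also $|\partial_t\Rm|/\sigma^2$.
\end{proof}

\section{The Structure of Solutions near the Borderline}

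\begin{theorem}\label{recog}
Given $\omega>0$, the following holds for small $\alpha$. If an $\alpha$-pinched flow has a point with $ts\ge1$ and $u\ge-\alpha$, then the component of the time slice containing that point is $\omega$-symmetric. In case {\rm(I)} its model is $\CP$.
\end{theorem}

\begin{proof}
Take $\alpha_i\to0$ and such points $(p_i,t_i)$, lying in components $X_i$. Rescale so that $s(p_i,t_i)=1$; then $t_i\ge1$. It suffices to show that the conclusion holds along a subsequence.

\textbf{Step 1.} Let $q_i\in X_i$ be points at which $s\to1$ and $u\to0$. By Proposition \ref{grad} there is $r>0$, independent of the sequence, with the following property. On $B(q_i,r)$, followed backward for time $r^2$, we have $\frac12\le s\le2$ and $|u|<(1-\mu)/10$. By (\ref{ucap}), no surgery interferes with this region.

Decreasing $r$, we pull the flows back by the exponential map at $q_i$ to balls in $\R^4$. No injectivity radius bound is needed for this. By Shi's estimates \cite{Sh}, a subsequence converges smoothly to a Ricci flow on $B_r\times(-r^2,0]$, which we call a local limit.

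In a local limit $u\le\bar u\le0$, and $u=0$ at the center at time $0$. By (\ref{Lu}) and the strong maximum principle, $u\equiv0$. Then $\bar u\le0$ forces $B\equiv0$. So the limit is Einstein, with $s\equiv1$ at time $0$, and $\min(P,Q)=-F\equiv0$.

It follows that $s\to1$, $u\to0$ and $B\to0$ uniformly on $B(q_i,r/2)$. Starting at $p_i$ and repeating this a bounded number of times, we get the same convergence on $B(p_i,10)$. There $\Ric\to\frac12g$. Since $\pi\sqrt6<10$, Myers' argument shows that this ball is all of $X_i$.

\textbf{Step 2.} We identify the local limits; the argument is that of the Einstein case in \cite{MW}. A local limit evolves by scaling, so at time $0$
$$\Delta A=A-A^2-2A^{\#},\qquad\Delta C=C-C^2-2C^{\#}.$$
As in (\ref{P}), $\Delta P\le(1-2a_3)P-(a_1^2+\theta a_2^2)/(1+\theta)$. Since $P\ge0$, either $P>0$ everywhere or $a_1\equiv a_2\equiv0$. The same holds for $Q$. We may thus orient each local limit so that $A$ has eigenvalues $(0,0,1)$ everywhere.

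Now let $q_i$ maximize $\min(a_3,c_3)/s$ on $X_i$. In the local limit at $q_i$, the function $c_3$ has a maximum at the center. At that point
$$0\ge c_3-c_3^2-2c_1c_2=c_3(c_1+c_2)-2c_1c_2 .$$
Since $c_1+c_2\ge0$, either $c_1=c_2=c_3=\frac13$ or $c_1=c_2=0$.

In the first case $C=\frac13\mathrm{Id}$ in every local limit, by the choice of $q_i$. This is the curvature of $\CP$. In the second case $Q\equiv0$ in this limit and, passing from ball to ball as in Step 1, in all of them. This is the curvature of $\Sp^2\times\Sp^2$, which is excluded in case (I) by $x+y\ge\delta'$.

In both cases $A$ and $C$ are harmonic and have constant norm, so they are parallel. Hence all covariant derivatives of the curvature tend to zero uniformly on $X_i$.
\end{proof}

An $\omega$-symmetric orbifold may be collapsed, and it need not be covered by its model. Weighted projective planes with large and nearly equal weights are examples. The next two lemmas give the topological information we need.

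\begin{lemma}\label{wps}
For small $\omega$, an $\omega$-symmetric orbifold $X$ with model $\CP$ is diffeomorphic to a finite quotient of a weighted projective plane.
\end{lemma}

\begin{proof}
Orient $X$ so that $x<y$. The top eigenvalue of $A$ is simple and defines a line subbundle $\ell\subset\Lambda^2_+$. Let $Y$ be the bundle of oriented orthonormal frames of $\Lambda^2_+$ whose first vector lies in $\ell$. It is a principal $O(2)$-orbibundle, with a connection obtained by projecting the Levi-Civita connection.

For $\CP$ itself, $Y$ consists of two copies of $\Sp^5/\mathbb Z_3$, and the connection metric is round for a suitable fiber length. Use that fiber length for $X$. The curvature of $Y$ is determined by $\Rm$ and finitely many of its derivatives, so it is nearly constant.

A compact strictly quarter-pinched orbifold of dimension at least three is finitely covered by a manifold \cite[Proposition 5.2]{BW}. So the universal cover $\tilde Y$ of a component of $Y$ is a compact manifold. We have $X=\tilde Y/H$, where $H$ is a compact one-dimensional group of isometries with finite stabilizers. By Huisken's theorem \cite{Hui}, the normalized Ricci flow deforms the metric of $\tilde Y$ to a round one, and it does so $H$-equivariantly. Thus $X\cong\Sp^5/H$ with $H\subset O(6)$. The identity component of $H$ is a circle acting without fixed points, and its quotient is a weighted projective plane.
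\end{proof}

\begin{lemma}\label{leaf}
Let $\omega$ be small, and let $X$ be an orientable orbifold which is spherical or $\omega$-symmetric. Suppose that $X$ has at most one singular point and that its underlying space $|X|$ is simply connected. Then $X$ is a manifold, diffeomorphic to $\Sp^4$ or to its model.
\end{lemma}

\begin{proof}
Rational Poincar\'e duality gives $\chi(|X|)\ge2$, so the orbifold Euler characteristic satisfies $\chi_{\rm orb}(X)>1$. In the $\omega$-symmetric case the Gauss--Bonnet formula then bounds the volume from below, and Myers' theorem bounds the diameter from above. By the compactness theorem for Riemannian orbifolds \cite[\S4]{KL}, a sequence of such orbifolds with $\omega\to0$ has a subsequence converging smoothly to a locally symmetric one.

In all cases, then, $X\cong X_0/G$, where $X_0$ is $\Sp^4$ or the model and $G$ is a finite group of orientation-preserving isometries. Moreover $\chi(X_0)/|G|>1$.

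Suppose $G\ne1$. Then $G$ has order $2$ or $3$. It has exactly one fixed point, because a free action would contradict $\pi_1(|X|)=1$. The inequality $\chi(X_0)>|G|$ rules out $\Sp^4$, and leaves only order $2$ for $\CP$. But an isometric involution of $\CP$ fixes a surface. On $\Sp^2\times\Sp^2$, an involution with isolated fixed points has an even number of them, and an isometry of order $3$ is a pair of rotations with at least four fixed points. Hence $G=1$.
\end{proof}

\section{Ricci Flow with Surgery}

The construction of the flow with surgery in \cite{CZ,CTZ} is organized around the \textbf{pinching assumption}: for some constants $\rho$ and $\Lambda$,
\begin{equation}\label{pinch}
\begin{gathered}
a_1+\rho>0,\quad c_1+\rho>0,\quad\max\{a_3,b_3,c_3\}\le\Lambda\min\{a_1+\rho,\,c_1+\rho\},\\
\frac{b_3}{\sqrt{(a_1+\rho)(c_1+\rho)}}\le1+\frac{\Lambda e^{\Lambda t}}{\max\{\log\sqrt{(a_1+\rho)(c_1+\rho)},\,2\}} .
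\end{gathered}
\end{equation}
These inequalities become weaker when $\rho$ is increased. We quote two results.

\medskip
\noindent\textbf{(A)} (Hamilton \cite[Theorems B1.1, B2.3, D3.1]{Ha97}; see \cite[Lemmas 2.1 and 5.3]{CZ}.) \emph{Every compact subset of the open cone of positive isotropic curvature lies in a family of closed convex sets $H_t$, $t\ge0$, which is preserved by the curvature ODE and on which {\rm(\ref{pinch})} holds for some $\rho,\Lambda$. On a bounded time interval, surgery on a sufficiently fine neck of sufficiently small radius preserves the condition $\Rm\in H_t$.}

\medskip
\noindent\textbf{(B)} (\cite[\S\S3--5]{CZ}, and \cite[\S\S3--4]{CTZ} for orbifolds.) \emph{Fix an initial metric with $R>0$ and constants $\rho,\Lambda$. The surgery parameters can be chosen, with necks as fine and as small as we wish, so that the Ricci flow with surgery can be continued, with finitely many surgeries, for as long as {\rm(\ref{pinch})} holds. At a surgery time the old orbifold is an orbifold connected sum of the new components and of spherical orbifolds.}
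\medskip

The references formulate (B) for an initial metric of positive isotropic curvature. That hypothesis serves in the construction to provide $R>0$ and (\ref{pinch}), and the argument proceeds from these two facts as follows.
\begin{itemize}
\item By (\ref{pinch}), every blow-up limit satisfies $a_3\le\Lambda a_1$, $c_3\le\Lambda c_1$ and $b_3^2\le a_1c_1$. The theory of ancient $\kappa$-solutions concerns only such limits.
\item Canonical neighborhoods, horns and surgery caps lie in the region of high curvature and are obtained from these limits.
\item Outside that region, the noncollapsing argument uses only $R\ge0$ and the bound on $|\Rm|$ in terms of $R$ given by (\ref{pinch}).
\item The one global use of positive isotropic curvature in \cite{CZ} is the exclusion of necks $\Sp^3/\Gamma\times\mathbb I$ by means of minimal spheres. The orbifold construction of \cite{CTZ} allows these necks and does not need it.
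\end{itemize}
Components evolve independently, so discarding additional ones does not affect (B).

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Choose $\alpha$ so small that Proposition \ref{persist} and Theorem \ref{recog} apply, and put $\eps=\frac12\alpha e^{-N_2}$. These choices depend only on $\delta$ and $\omega$, and in case (II) only on $\omega$. Run the Ricci flow with surgery of accuracy $\alpha$, with one additional rule:

\emph{discard a component as soon as it contains a point with $ts\ge1$ and $u\ge-\alpha$.}

\noindent What remains satisfies (\ref{rule}). By Proposition \ref{persist} the flow is $\alpha$-pinched, including at the moments of discarding. By Theorem \ref{recog}, each component discarded under this rule is $\omega$-symmetric, with model $\CP$ in case (I).

It remains to verify (\ref{pinch}), with constants independent of the surgery parameters. Choose $\tau>0$ so that the flow is smooth and $s<1/\tau$ on $[0,\tau]$. Put $s_0=2/\tau$. Every point with $s\ge s_0$ occurs after time $\tau$, so it has $ts>1$ and $u\le-\alpha$. At such a point
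$$x,y\ge2\alpha s,\qquad|\Rm|\le Ns .$$
Hence the curvature tensors at points with $s=s_0$ lie in a fixed compact subset of the open cone of positive isotropic curvature. Let $H_t$ be the family which (A) associates with this subset, and perform surgery only at curvature much larger than $s_0$.

Apply Hamilton's maximum principle on the region $\{s\ge s_0\}$. This region is initially empty, and $\Rm\in H_t$ on its lateral boundary. By (A), surgeries preserve the inclusion. So $\Rm\in H_t$, and (\ref{pinch}) holds, throughout the region. On the complement $|\Rm|\le Ns_0$, so (\ref{pinch}) holds there too after a fixed increase of $\rho$.

Thus (B) applies for as long as the solution is nonempty. Since $\frac{d}{dt}R_{\min}\ge\frac12R_{\min}^2$, it becomes extinct by time $2/R_{\min}(0)$. There are finitely many surgeries, hence finitely many components, and the theorem follows.
\end{proof}

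\begin{proof}[\textbf{Proof of Corollaries \ref{corI} and \ref{corII}}]
Fix $\omega$ as in Lemmas \ref{wps} and \ref{leaf}. By Theorem \ref{main}, $M$ is an orbifold connected sum of spherical and $\omega$-symmetric orbifolds $X_v$. These are indexed by the vertices of a finite graph whose edges are the necks. In case (I), Lemma \ref{wps} gives the stated list of summands.

The groups $\pi_1^{\rm orb}(X_v)$ are finite by Myers' theorem. By van Kampen's theorem, $\pi_1(M)$ is the fundamental group of a finite graph of finite groups, possibly with noninjective edge maps. Replacing each vertex and edge group by its image in $\pi_1(M)$ makes the edge maps injective and does not change the fundamental group. So $\pi_1(M)$ is virtually free \cite{KPS}.

Now let $M$ be simply connected. Then the graph is a tree and each $X_v$ is orientable. Collapsing the complementary branches gives a map $M\to|X_v|$ which is onto on fundamental groups. So each $|X_v|$ is simply connected.

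Since $M$ is a manifold, the singular points of $X_v$ correspond exactly to the edges at $v$ with nontrivial group. If such edges existed, the forest they form would have a leaf. That leaf would be a summand with exactly one singular point, contradicting Lemma \ref{leaf}. Hence every $X_v$ is a manifold and, by the same lemma, is diffeomorphic to $\Sp^4$ or to its model. By Cerf's theorem on the diffeomorphisms of $\Sp^3$, the sum is an ordinary connected sum.

Conversely, (I) and (II) define open convex $O(4)$-invariant cones of curvature tensors. For $\delta<\frac16$ and any $\eps>0$, both contain the tensors of $\Sp^4$, $\CP$ and $\Sp^3\times\R$, and the second contains that of $\Sp^2\times\Sp^2$. By \cite[Theorem A]{Ho}, such a cone containing the tensor of $\Sp^3\times\R$ is stable under connected sums.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{corM}}]
The largest eigenvalues of $W^\pm$ are $\lambda_+=R/6-x/2$ and $\lambda_-=R/6-y/2$, and $6(\lambda_+^2+\lambda_-^2)\le|W|^2$. So the hypothesis gives
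$$6(\lambda_+^2+\lambda_-^2)+2|\Rico|^2<(\tfrac16+\eps)R^2 .$$
Expanding $\lambda_+^2$ yields $x>2|\Rico|^2/R-\eps R$, and likewise for $y$. Moreover, for small $\eps$,
$$\tfrac12(x+y)=\tfrac13R-\lambda_+-\lambda_->\Bigl(\tfrac13-\sqrt{\tfrac1{18}+\tfrac\eps3}\Bigr)R>\tfrac1{12}R .$$
Thus (I) holds with $\delta=\frac1{12}$, and Corollary \ref{corI} applies. The converse again follows from \cite[Theorem A]{Ho}.
\end{proof}

\section*{Appendix. A Concavity Inequality}

\begin{proof}[\textbf{Proof of Lemma \ref{conc}}]
We may assume $S=\operatorname{diag}(p_1,\dots,p_4)$ with $\sum p_i=1$. Write
$$S^{-1/2}T_kS^{-1/2}=\tau_k\,\mathrm{Id}+X_k,\qquad\tr X_k=0,$$
and put $w_k=\sum_ip_i(X_k)_{ii}$ and $v_k=\tr T_k=\tau_k+w_k$. In the direction $T_k$, the first derivative of $\log\Psi_0$ is $\frac3{10}(v_k+4\tau_k)$ and the second is $-\frac3{10}(v_k^2+4\tau_k^2+|X_k|^2)$. Hence
$$-\frac1{\Psi_0}\sum_kd^2\Psi_0(T_k,T_k)=\frac3{10}\,\mathcal Q,\qquad
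\mathcal Q=\sum_k\Bigl(|X_k|^2+4v_kw_k-\frac45w_k^2-\frac52v_k^2\Bigr).$$
The constraint on the $T_k$ becomes
\begin{equation}\tag{A.1}
(p_j+\kappa)v_j=p_j\bigl(w_j-(X_j)_{jj}\bigr)-\sqrt{p_j}\sum_{k\ne j}\sqrt{p_k}\,(X_k)_{kj}.
\end{equation}
So $\mathcal Q$ is a quadratic form in $X=(X_1,\dots,X_4)$ which depends continuously on $\kappa$ and on $p$ in the \emph{closed} simplex. Also $\sum|T_k|^2\le N|X|^2$. By compactness, it suffices to show that $\mathcal Q$ is positive definite for $\kappa=\frac12$ and every $p$ in the closed simplex.

For each $j$, the quantities $v_j$ and $w_j$ involve only the numbers $d_i=(X_j)_{ii}$ and the entries $(X_k)_{kj}$ with $k\ne j$. These sets of variables are disjoint for different $j$, and the remaining entries contribute only their squares. So fix $j$, drop it from $p_j,v_j,w_j$, and consider
$$\mathcal Q_j=\sum_id_i^2+2\sum_{k\ne j}(X_k)_{kj}^2+4vw-\frac45w^2-\frac52v^2 .$$

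Write $w=pd_j+(1-p)e$, where $e$ is a convex combination of the $d_k$ with $k\ne j$. Since $\sum d_i=0$, each such $d_k$ satisfies $\sum d_i^2\ge d_j^2+d_k^2+\frac12(d_j+d_k)^2$. By convexity the same holds with $e$ in place of $d_k$. With $h=e-d_j$ and $\xi=\frac12-p\in[-\frac12,\frac12]$, this reads
$$\sum d_i^2\ge\tfrac12h^2+4(w-\xi h)^2 .$$
By the Cauchy--Schwarz inequality, (A.1) takes the form
$$(1-\xi)v=(\tfrac14-\xi^2)h-(\tfrac14-\xi^2)^{1/2}\zeta,\qquad\zeta^2\le\sum_{k\ne j}(X_k)_{kj}^2 .$$
Completing the square in $w$ gives
\begin{equation}\tag{A.2}
\mathcal Q_j\ge\tfrac{16}5\bigl(w+\tfrac58(v-2\xi h)\bigr)^2+(\tfrac12-\xi^2)h^2+5\xi hv+2\zeta^2-\tfrac{15}4v^2 .
\end{equation}

If $\xi=\pm\frac12$, then $v=0$, and the right side is positive definite in $(w,h,\zeta)$. Otherwise we eliminate $\zeta$, and the last four terms of (A.2) become
$$(1-3\xi^2)h^2+(9\xi-4)hv+\Bigl(\frac{8(1-\xi)^2}{1-4\xi^2}-\frac{15}4\Bigr)v^2 .$$
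The leading coefficient is positive. The discriminant, multiplied by $-(1-4\xi^2)$, equals
$$1+8\xi+24\xi^2-96\xi^3+48\xi^4 .$$
For $\xi\le0$ this is positive, because $1+8\xi+24\xi^2>0$. For $0\le\xi\le\frac12$ it equals $1+8\xi(1+3\xi-12\xi^2+6\xi^3)$. The cubic factor is concave on that interval, with end values $1$ and $\frac14$, so the expression is again positive.

Thus $\mathcal Q_j\ge0$, and equality forces $v=w=0$. In that case $\mathcal Q_j$ is a sum of squares of its variables, so they all vanish.
\end{proof}

\end{document}
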